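\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathptmx}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\B}{\mathsf{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\m}{\overline{m}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{\textit{Step #1}}\ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{Uniqueness and optimality of belief propagation\\ for the sparse stochastic block model\\ with two unbalanced communities}
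\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sparse stochastic block model with two communities of arbitrary proportions, in which the probability of a link depends only on whether its endpoints lie in the same community. Our main result is that the distributional equation of belief propagation has at most one non-trivial solution, for every average degree, every signal strength and arbitrary independent side information on the nodes. Over the full range of parameters, this was known only for balanced communities with symmetric side information. It follows that for unbalanced communities, belief propagation computes the posterior marginals to any fixed accuracy in linear time, so the model has no computationally hard phase. It also follows that the Hamilton-Jacobi equation of Dominguez and Mourrat develops no shocks, and that their conjecture for the asymptotic mutual information holds. Finally, we show that the variational formula valid in the disassortative case can fail in the assortative case. The proof uses a Hilbert space in which the asymmetry of the model can be discarded as a multiplier of modulus at most one.
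\end{abstract}

\section{Introduction and main results}

The stochastic block model is a random graph whose links carry information about a hidden partition of its nodes. One would like to know how much of the partition the graph reveals, and whether this information can be extracted quickly. When the average degree is bounded, the cavity method \cite{DKMZ} reduces both questions to a fixed-point equation on a space of probability measures. The coexistence of several stable solutions to this equation is the mechanism behind first-order phase transitions and conjecturally hard phases. In this paper we prove that this coexistence never occurs in the two-community model which we now describe.

Fix $p\in(0,1)$, $c>0$ and $\Delta\in(-c,c)\setminus\{0\}$. Let $P^*$ be the law on $\{-1,+1\}$ with $P^*(1)=p$, and set
\begin{equation}
\m=2p-1\quad\text{and}\quad \theta=\Delta/c.
\end{equation}
The labels $\sigma_1^*,\ldots,\sigma_N^*$ are independent with law $P^*$. Given the labels, the graph $\mathbf G_N$ contains each edge $\{i,j\}$ independently with probability
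\begin{equation}\label{e.model}
\frac{c+\Delta\sigma_i^*\sigma_j^*}{N}.
\end{equation}
The model is \emph{assortative} if $\Delta>0$ and \emph{disassortative} if $\Delta<0$.

The balanced case $p=1/2$ is well understood. Following \cite{MNS2,ACGP}, Yu and Polyanskiy \cite{YP} proved that it has at most one non-trivial fixed point. This determines the asymptotic mutual information and the optimal accuracy; see \cite{HHMRS} for robust algorithms built on this result. Much less is known for $p\neq1/2$. Zhang, Moore and Newman \cite{ZMN} predicted that the detectability transition disappears. Mossel and Xu \cite{MX} bounded the optimal accuracy in terms of two fixed points in the limit of large degree, and left open whether these coincide for unbalanced communities. Dominguez and Mourrat \cite{DM1} conjectured that the asymptotic mutual information is described by a Hamilton-Jacobi equation. They proved one inequality in general, and both in the disassortative case, extending \cite{CKPZ}. In \cite{DM3} they proved uniqueness of the fixed point at small signal-to-noise ratio, and wrote that they did not expect it to hold for all parameters.

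To state our results, let $\M_+$ be the set of finite non-negative measures on $[-1,1]$ with the weak topology, and let $\M_p$ be the subset of probability measures with mean $\m$. Any noisy observation of a label is summarized by the law $\rho\in\M_p$ of its posterior mean $y$; the label and $y$ then have joint law $\frac12(1+\sigma y)\ud\rho(y)$. The absence of an observation corresponds to $\rho=\delta_{\m}$. Given $t\ge0$, $y\in[-1,1]$ and a finite family $\Pi$ of points in $[-1,1]$, define
\begin{equation}\label{e.R}
R(y,\Pi)=\frac{L_{+1}-L_{-1}}{L_{+1}+L_{-1}},\qquad L_\sigma=(1+\sigma y)\,e^{-t\Delta\m\sigma}\prod_{x\in\Pi}(1+\theta\sigma x).
\end{equation}
For $\rho,\nu\in\M_p$, sample $(\sigma,y)$ as above, and then a Poisson point process $\Pi$ with intensity $t(c+\Delta\sigma x)\ud\nu(x)$. Bayes' formula gives $R(y,\Pi)=\E[\sigma\,|\,y,\Pi]$, and we denote the law of this random variable by $\B_{t,\rho}(\nu)\in\M_p$. This is the belief propagation operator with side information $\rho$. Since $R$ is continuous, it is jointly continuous in $(t,\rho,\nu)$. The model \eqref{e.model} corresponds to $t=1$ and $\rho=\delta_{\m}$.

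\begin{theorem}\label{t.unique}
For every $t\ge0$ and $\rho\in\M_p$, the map $\B_{t,\rho}$ has at most one fixed point in $\M_p$ other than $\delta_0$. If $\rho\neq\delta_0$, which is automatic when $p\ne1/2$, then it has exactly one fixed point, and this fixed point is not $\delta_0$.
\end{theorem}

The first consequence is algorithmic. Suppose that we see $\mathbf G_N$ together with conditionally independent observations $y=(y_i)_{i\le N}$ of the labels, each described by $\rho$. Write $l\sim i$ for adjacency. Belief propagation starts from $x^{(0)}_{i\to j}=\m$ and computes, with $t=1$,
\begin{equation}\label{e.BP}
x^{(k+1)}_{i\to j}=R\big(y_i,(x^{(k)}_{l\to i})_{l\sim i,\,l\neq j}\big),\qquad x_i^{(k+1)}=R\big(y_i,(x^{(k)}_{l\to i})_{l\sim i}\big).
\end{equation}
Each round takes $O(N)$ arithmetic operations on average.

\begin{theorem}\label{t.BP}
Suppose that $\rho\ne\delta_0$, and let $\nu^*$ be the fixed point of $\B_{1,\rho}$. There exist $C<\infty$ and $\kappa_0<1$ such that for every $k\geq1$,
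\begin{equation}
\limsup_{N\to\infty}\E\Big(\E[\sigma_1^*\,|\,\mathbf G_N,y]-x_1^{(k)}\Big)^2\le C\kappa_0^k.
\end{equation}
Moreover, the law of $\E[\sigma_1^*\,|\,\mathbf G_N,y]$ converges to $\nu^*$.
\end{theorem}

In particular, the smallest expected proportion of misclassified nodes converges to $\frac12(1-\int|x|\ud\nu^*)$. The signs of $(x_i^{(k)})$ come within $\epsilon$ of this value after $O(\log(1/\epsilon))$ rounds. For $p\neq1/2$ this requires neither side information nor a spectral initialization.

The second consequence concerns the enriched model of \cite{DM1}. By a \emph{test} on $z\in[-1,1]$ we mean a trial with success probability $(c+\Delta z)/N$. Given $t\geq 0$ and $\mu\in\M_+$, perform a Poisson number with mean $t\binom N2$ of tests on $z=\sigma_i^*\sigma_j^*$, for independent uniform pairs $(i,j)\in\{1,\ldots,N\}^2$. For each $i$, also test $z=\sigma_i^*x$ at each point $x$ of an independent Poisson process with intensity $N\mu$. The pairs, the points and the outcomes are observed. Let $\exp H_N^{t,\mu}(\sigma)$ be the product of $c+\Delta z$ over successes and of $1-(c+\Delta z)/N$ over failures, with $\sigma$ in place of $\sigma^*$. The enriched free energy is
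\begin{equation}
\overline F_N(t,\mu)=\frac1N\E\log\int\exp H_N^{t,\mu}(\sigma)\ud (P^*)^{\otimes N}(\sigma).
\end{equation}
With $g(z)=(c+\Delta z)(\log(c+\Delta z)-1)$, it is shown in \cite{DM1} that
\begin{equation}\label{e.MI}
\frac1NI(\mathbf G_N;\sigma^*)=\frac12\E g(\sigma_1^*\sigma_2^*)-\overline F_N(1,0)+o_N(1).
\end{equation}
Given $\sigma_1^*$, let $\Pi(\mu)$ be a Poisson process with intensity $(c+\Delta\sigma_1^*x)\ud\mu(x)$. Denote by $\Gamma(\mu)$ the law of $\E[\sigma_1^*\,|\,\Pi(\mu)]$, write $G_\mu(x)=\int g(xy)\ud\mu(y)$, and set
\begin{align}
\psi(\mu)&=-c\mu[-1,1]+\E\log\int e^{-\Delta\sigma\int x\ud\mu}\prod_{x\in\Pi(\mu)}(c+\Delta\sigma x)\ud P^*(\sigma),\label{e.psi}\\
\Par_{t,\mu}(\nu)&=\psi(\mu+t\nu)-\frac t2\int G_\nu\ud\nu.
\end{align}
Conjecture 1 of \cite{DM1} states that $\overline F_N(1,0)$ converges to $f(1,0)$, where $f$ is the viscosity solution to
\begin{equation}\label{e.HJ}
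\partial_tf=\mathsf C_\infty(D_\mu f),\qquad f(0,\cdot)=\psi,\qquad\text{with }\ \mathsf C_\infty(G_\nu)=\frac12\int G_\nu\ud\nu.
\end{equation}
Here $D_\mu f$ is the density of the Gateaux derivative; the construction of $f$ is recalled in Section~\ref{s.HJ}. The map $\Gamma$ is continuous, and $\B_{t,\Gamma(\mu)}(\nu)=\Gamma(\mu+t\nu)$. By Theorem~\ref{t.unique}, we may therefore define $\nu_{t,\mu}$ to be the solution in $\M_p\setminus\{\delta_0\}$ of
\begin{equation}\label{e.FP}
\nu=\Gamma(\mu+t\nu)
\end{equation}
if there is one, and to be $\delta_0$ otherwise. We call $\mu$ \emph{degenerate} if $\Gamma(\mu)=\delta_0$, that is, if $p=1/2$ and $\mu$ is a multiple of $\delta_0$.

\begin{theorem}\label{t.HJ}
For every $t\ge0$ and $\mu\in\M_+$,
\begin{equation}\label{e.limit}
\lim_{N\to\infty}\overline F_N(t,\mu)=\Par_{t,\mu}(\nu_{t,\mu})=f(t,\mu).
\end{equation}
On the set where $\mu$ is not degenerate, $\nu_{t,\mu}$ is continuous in $(t,\mu)$, and $f$ solves \eqref{e.HJ} in the classical sense with $D_\mu f(t,\mu)=G_{\nu_{t,\mu}}$. In particular, for every $p$, $c$ and $\Delta$,
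\begin{equation}
\lim_{N\to\infty}\frac1NI(\mathbf G_N;\sigma^*)=\frac12\E g(\sigma_1^*\sigma_2^*)-\Par_{1,0}(\nu_{1,0}).
\end{equation}
\end{theorem}

As explained in \cite{DM1}, the solutions to \eqref{e.FP} index the characteristic lines of \eqref{e.HJ} through $(t,\mu)$. For $p\ne1/2$ these lines therefore never cross, and the model has no first-order phase transition.

When $\Delta<0$, the limit of $\overline F_N(1,0)$ is also the supremum of $\Par_{1,0}$ over $\M_p$. Whether this remains true for two assortative communities was left open in \cite{DM1,DM3}. It does not. Write $\gamma(z)=(1+z)\log(1+z)-z$.

\begin{proposition}\label{p.var}
Let $p=1/2$ and $\theta\in(0,1)$. For every $c$ in the non-empty range $\gamma(\theta)/\gamma(\theta^2)<c\le\theta^{-2}$, we have $\lim_{N\to\infty}\overline F_N(1,0)<\sup_{\M_p}\Par_{1,0}$.
\end{proposition}

The form of \eqref{e.model} matters for Theorem~\ref{t.unique}. Uniqueness can fail with more communities \cite{GP}. Several fixed points also appear for two very unbalanced communities with different internal densities \cite{Mon,MX,CLM}, and we make no claim about such models. We also use the Poisson degree distribution, whereas \cite{YP} allows general degrees in the symmetric setting.

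The proof in \cite{YP} compares channels in the degradation order and relies on the symmetry between the two labels. We proceed differently. We take the Fourier transform of the log-likelihood ratio under the Bhattacharyya weight, which turns the combination of messages at a node into a product, as is familiar in coding theory \cite{RU}. In a suitable weighted $L^2$ space, the passage of a message along an edge is diagonal in a basis of Meixner-Pollaczek polynomials. The prior, the side information and the skewness of the messages enter only through a multiplier of modulus at most one. Uniqueness then reduces to a bound on the norm of one self-adjoint operator.

Several ingredients have precedents. Our metric is a damped version of the entropy distance in \cite{KYMP}, and contraction through the Bhattacharyya coefficient was used in \cite{ACGP} for a restricted range of parameters. Linear estimators on trees appear in \cite{EKPS}. Lemma~\ref{l.barta} is an analogue of Barta's inequality \cite{Barta} for a difference operator with imaginary shifts, of the kind studied in \cite{OS}. The passage from trees to graphs follows \cite{MNS1,MNS2,MX}.

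The paper is organized as follows. Section~\ref{s.fourier} sets up the Fourier representation, and Section~\ref{s.unique} proves Theorem~\ref{t.unique}. Theorems~\ref{t.BP} and~\ref{t.HJ} are proved in Sections~\ref{s.posterior} and~\ref{s.HJ}, and Proposition~\ref{p.var} in Section~\ref{s.var}. An inequality in one variable is postponed to Appendix~\ref{s.app}.

\section{The fixed-point equation in Fourier space}\label{s.fourier}

In this section, we bound the Lipschitz constant of $\B=\B_{t,\rho}$ by the norm of a self-adjoint operator. The map $\B_{0,\rho}$ is constant, so we assume that $t>0$, and we write
\begin{equation}
\tau=|\theta|\in(0,1),\qquad\lambda=tc,\qquad\alpha=\lambda\tau^2.
\end{equation}
For $x=\tanh h\in(-1,1)$ and $\omega\in\R$, define
\begin{equation}
e_x(\omega)=(1+x)^{\frac{1+\ii\omega}2}(1-x)^{\frac{1-\ii\omega}2}=\frac{e^{\ii\omega h}}{\cosh h},
\end{equation}
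and set $e_{\pm1}=0$. Let $k_x(\omega)=1+\ii\omega x-e_x(\omega)$, so that $k_{-x}=\overline{k_x}$ and $\Re k_x\geq 0$. To a probability measure $\nu$ on $[-1,1]$ we attach the functions
\begin{equation}
\widehat\nu=\int e_x\ud\nu(x),\qquad\Phi_\nu=\lambda\int k_{\theta x}\ud\nu(x),\qquad\varphi_\nu=\Re\Phi_\nu.
\end{equation}

\begin{lemma}\label{l.fourier}
For every $\nu\in\M_p$, we have $\widehat{\B(\nu)}=\widehat\rho\,e^{-\Phi_\nu}$.
\end{lemma}

\begin{proof}
Let $\E_0$ be the expectation under which $y$ has law $\rho$ and $\Pi$ is an independent Poisson process with intensity $\lambda\nu$. The law of $(\sigma,y,\Pi)$ has density $L_\sigma/2$ with respect to the product of the counting measure and this reference law. Since $1\pm R=2L_{\pm1}/(L_{+1}+L_{-1})$,
\[
\widehat{\B(\nu)}=\E_0\,\frac{L_{+1}+L_{-1}}2\,e_R=\E_0\,L_{+1}^{\frac{1+\ii\omega}2}L_{-1}^{\frac{1-\ii\omega}2}=\widehat\rho\,e^{-\ii\omega\lambda\theta\m}\,\E_0\prod_{x\in\Pi}e_{\theta x}.
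\]
The last expectation equals $\exp(\lambda\int(e_{\theta x}-1)\ud\nu)$, and $\m=\int x\ud\nu$.
\end{proof}

Let $\HH$ be the complex Hilbert space with inner product
\begin{equation}
(u,v)=\int_\R\overline u\,v\,w\ud\omega,\qquad w(\omega)=\frac1{2(1+\omega^2)\cosh(\pi\omega/2)}.
\end{equation}
We will use the classical integral
\begin{equation}\label{e.sech}
\int_\R\frac{e^{\ii\omega h}\ud\omega}{2\cosh(\pi\omega/2)}=\frac1{\cosh h},\qquad\text{that is,}\qquad\int_\R\frac{e_x(\omega)\ud\omega}{2\cosh(\pi\omega/2)}=1-x^2.
\end{equation}
A direct computation gives, for $|x|<1$,
\begin{equation}\label{e.second}
k_x'':=\partial_x^2k_x=\frac{1+\omega^2}{(1-x^2)^2}\,e_x.
\end{equation}
Define polynomials $P_n$ by $e_x(\omega)=\sum_{n\ge0}x^nP_n(\omega)$. Then $P_0=1$, $P_1=\ii\omega$, and $P_n$ has degree $n$. Let $\V$ be the space of polynomials divisible by $1+\omega^2$.

\begin{lemma}\label{l.basis}
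The polynomials $(P_n)_{n\ge2}$ span $\V$ and form an orthogonal basis of $\HH$, with $\|P_n\|^2=\frac1{n(n-1)}$. For every $x\in[-1,1]$, we have $k_x=-\sum_{n\ge2}x^nP_n$ in $\HH$.
\end{lemma}

\begin{proof}
By \eqref{e.second}, each $P_n$ with $n\ge2$ belongs to $\V$, and these polynomials span $\V$ because of their degrees. The space $\V$ is dense in $\HH$ since the measure $(1+\omega^2)^2w\ud\omega$ has an exponential moment. Let $x=\tanh h$ and $x'=\tanh h'$. Combining \eqref{e.sech} and \eqref{e.second} with the identity $(1-\partial_h^2)(\cosh h)^{-1}=2(\cosh h)^{-3}$ gives
\[
(k_x'',k_{x'}'')=\frac{2\cosh^3h\,\cosh^3h'}{\cosh^3(h-h')}=\frac2{(1-xx')^3}=\sum_{n\ge2}n(n-1)(xx')^{n-2}.
\]
Differentiating at $x=x'=0$ yields the orthogonality and the norms. The series for $k_x$ therefore converges in $\HH$, uniformly in $x\in[-1,1]$. Its sum is $k_x$ for $|x|<1$ by pointwise convergence, and for $x=\pm1$ by continuity, as $|k_x|\le2+|\omega|$.
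\end{proof}

Let $\NN$ be the self-adjoint operator with $\NN P_n=nP_n$, and let $S=\tau^{\NN/2}$. This operator is compact and injective. If $\nu,\nu'\in\M_p$ have moments $(m_n)$ and $(m_n')$, then Lemma~\ref{l.basis} shows that
\begin{equation}\label{e.diff}
\widehat\nu-\widehat{\nu'}=\sum_{n\ge2}(m_n-m_n')P_n\quad\text{and}\quad\Phi_{\nu'}-\Phi_\nu=\lambda\theta^{\NN}\big(\widehat\nu-\widehat{\nu'}\big).
\end{equation}
In particular, we obtain a metric on $\M_p$ by setting
\begin{equation}\label{e.metric}
\mathsf d(\nu,\nu')=\big\|S\big(\widehat\nu-\widehat{\nu'}\big)\big\|=\Big(\sum_{n\ge2}\frac{\tau^n(m_n-m_n')^2}{n(n-1)}\Big)^{1/2}.
\end{equation}
We identify a bounded function of $\omega$ with the corresponding multiplication operator on $\HH$, and define
\begin{equation}
\kappa(\nu)=\lambda\,\big\|S\,e^{-\varphi_\nu}S\big\|.
\end{equation}

\begin{lemma}\label{l.contract}
For every $\nu,\nu'\in\M_p$,
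\begin{equation}
\mathsf d\big(\B(\nu),\B(\nu')\big)\le\frac{\kappa(\nu)+\kappa(\nu')}2\,\mathsf d(\nu,\nu').
\end{equation}
\end{lemma}

\begin{proof}
Write $\theta^\NN=SUS$ with the unitary operator $U=(\operatorname{sgn}\theta)^\NN$. By Lemma~\ref{l.fourier} and \eqref{e.diff},
\[
S\big(\widehat{\B(\nu)}-\widehat{\B(\nu')}\big)=\lambda\,(SMS)\,US\big(\widehat\nu-\widehat{\nu'}\big),\qquad M=\widehat\rho\int_0^1e^{-(1-s)\Phi_\nu-s\Phi_{\nu'}}\ud s.
\]
Since $|\widehat\rho|\le1$ and the exponential is convex, $|M|\le W:=\frac12(e^{-\varphi_\nu}+e^{-\varphi_{\nu'}})$. The Cauchy-Schwarz inequality gives $|(Su,MSv)|^2\le(Su,WSu)(Sv,WSv)$. Hence $\lambda\|SMS\|\le\lambda\|SWS\|\le\frac12(\kappa(\nu)+\kappa(\nu'))$.
\end{proof}

\section{Uniqueness of the fixed point}\label{s.unique}

The core of the paper is the following estimate.

\begin{proposition}\label{p.stable}
Let $\nu\ne\delta_0$ be a probability measure on $[-1,1]$ such that
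\begin{equation}\label{e.hyp}
\Re\widehat\nu\le e^{-\varphi_\nu}\quad\text{on }\R.
\end{equation}
Then $\kappa(\nu)<1$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.unique} assuming Proposition~\ref{p.stable}]
By Lemma~\ref{l.fourier}, every fixed point satisfies \eqref{e.hyp}. Lemma~\ref{l.contract} then forces any two fixed points different from $\delta_0$ to coincide. A fixed point exists by the Schauder-Tychonoff theorem, since $\M_p$ is compact and convex. If $\rho\ne\delta_0$, then any fixed point has $\widehat\nu(0)\le\widehat\rho(0)<1$, so it is not $\delta_0$.
\end{proof}

For the rest of this section we fix $\nu$ as in Proposition~\ref{p.stable}, and write
\[
\varphi=\varphi_\nu,\qquad q=\int x^2\ud\nu(x)>0,\qquad r=\alpha q,\qquad s\oplus b=\frac{s+b}{1+sb}.
\]
After an a priori bound, we treat the cases $\lambda\ge2\alpha-1$ and $\lambda<2\alpha-1$ by different arguments. The first uses a maximum principle in the variable $x$, and the second an operator inequality in the variable $\omega$.

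\begin{lemma}\label{l.linear}
There is a probability measure $\nu^\circ$ on $(-1,1)$ with $\widehat{\nu^\circ}=e^{-\varphi}$ such that, for every $s\in(-1,1)$,
\begin{equation}\label{e.J}
J(s):=\int\frac{1-b^2}{1+sb}\ud\nu^\circ(b)<\frac1{1+(1-s^2)r}.
\end{equation}
Moreover, $r>\alpha-1$.
\end{lemma}

\begin{proof}
Let $\widetilde\nu$ be the average of $\nu$ and its reflection, so that $\Phi_{\widetilde\nu}=\varphi$. Observe a sign $\sigma$ through a Poisson process $\Pi$ with intensity $\lambda(1+\theta\sigma x)\ud\widetilde\nu(x)$. Let $b=b(\Pi)\in(-1,1)$ be the posterior mean when $\sigma$ is uniform, and let $\nu^\circ$ be its law in that case. Lemma~\ref{l.fourier} with $p=1/2$ and $\rho=\delta_0$ gives $\widehat{\nu^\circ}=e^{-\varphi}$.

Now let $\sigma$ have mean $s$. This tilts the law of $\Pi$ by $1+sb$, and the posterior mean becomes $s\oplus b$. Since
\begin{equation}\label{e.oplus}
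1-(s\oplus b)^2=\frac{(1-s^2)(1-b^2)}{(1+sb)^2},
\end{equation}
the minimal mean-square error is $(1-s^2)J(s)$. Given $\sigma$, the statistic $Y=\theta\sum_{x\in\Pi}x$ has mean $r\sigma$ and variance $r$, because $\widetilde\nu$ is symmetric. The best affine function of $Y$ therefore has mean-square error $(1-s^2)/(1+(1-s^2)r)$. This estimator is unbounded, so it is not the posterior mean, and \eqref{e.J} follows.

Integrating \eqref{e.hyp} by means of \eqref{e.sech} gives $1-q\le J(0)<1/(1+\alpha q)$. As $q>0$, this rearranges to $\alpha q>\alpha-1$.
\end{proof}

\begin{lemma}\label{l.caseA}
If $\lambda\ge2\alpha-1$, then $\kappa(\nu)<1$.
\end{lemma}

\begin{proof}
The operator $\lambda Se^{-\varphi}S$ is compact and positive, so it has an eigenvector $u\neq0$ with eigenvalue $\kappa=\kappa(\nu)$. The function $v=Su$ satisfies $\kappa v=\lambda\tau^\NN(e^{-\varphi}v)$. For $|x|<1$, set
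\[
V(x)=(1-x^2)\,(k_x'',v)=-(1-x^2)\sum_{n\ge2}n(n-1)x^{n-2}\tau^{n/2}(P_n,u).
\]
This function is bounded and not identically zero. Write $s=\tau x$. Since $\tau^\NN k_x''=\tau^2k_s''$, we have $\kappa\,(k_x'',v)=\alpha\,(e^{-\varphi}k_s'',v)$. The identity $e_se_b=(1+sb)e_{s\oplus b}$, together with \eqref{e.second} and \eqref{e.oplus}, gives
\[
e^{-\varphi}k_s''=\int e_bk_s''\ud\nu^\circ(b)=\int\frac{(1-b^2)^2}{(1+sb)^3}\,k''_{s\oplus b}\ud\nu^\circ(b).
\]
Using \eqref{e.oplus} once more, we obtain
\[
\kappa V(x)=\alpha\,\frac{1-x^2}{1-s^2}\int\frac{1-b^2}{1+sb}\,V(s\oplus b)\ud\nu^\circ(b).
\]
Taking the supremum of the absolute value shows that
\begin{equation}\label{e.schur}
\kappa\le\max_{|x|\le1}\ \alpha\,\frac{1-x^2}{1-\tau^2x^2}\,J(\tau x).
\end{equation}
The maximum is attained by continuity. In view of the strict inequality \eqref{e.J}, it remains to check that
\[
(1-s^2)\big(1+(1-s^2)r\big)\ge\alpha(1-x^2).
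\]
This is clear if $\alpha\le1$. If $\alpha>1$, then $r>\alpha-1$ implies that the left side is at least $\alpha-(2\alpha-1)s^2\ge\alpha-\lambda s^2=\alpha(1-x^2)$.
\end{proof}

For the remaining case, we represent $\NN$ as a difference operator. For an entire function $v$, let
\begin{equation}\label{e.D}
\mathsf Dv(\omega)=\frac12v(\omega)-\frac{1+\ii\omega}4\,v(\omega+2\ii)-\frac{1-\ii\omega}4\,v(\omega-2\ii).
\end{equation}
Since $e_x(\omega\pm2\ii)=\frac{1\mp x}{1\pm x}e_x(\omega)$, we have for $|x|<1$ that
\begin{equation}\label{e.Euler}
\mathsf De_x=\Big(\frac{1+\ii\omega}2\,\frac x{1+x}-\frac{1-\ii\omega}2\,\frac x{1-x}\Big)e_x=x\partial_xe_x.
\end{equation}
Thus $\mathsf DP_n=nP_n$ for all $n\geq0$, and $\mathsf D=\NN$ on $\V$. This is a form of the Meixner-Pollaczek difference equation \cite[Section 9.7]{KLS}.

\begin{lemma}\label{l.form}
Let $u$ be holomorphic near the strip $\{|\operatorname{Im}z|\le1\}$ and polynomially bounded on it. Let $v$ be entire and polynomially bounded on $\{|\operatorname{Im}z|\le2\}$. If $u$ and $v$ are real on $\R$ and vanish at $\pm\ii$, then
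\begin{equation}\label{e.form}
\int_\R u\,(\mathsf Dv)\,w\ud\omega=\frac12\int_\R uvw\ud\omega+\frac14\int_\R\frac{\Re\big[\,\overline{u(z+\ii)}\,v(z+\ii)\big]}{z\sinh(\pi z/2)}\ud z.
\end{equation}
\end{lemma}

\begin{proof}
The second term in \eqref{e.D} contributes
\[
-\frac18\int_\R\frac{u(\omega)\,v(\omega+2\ii)}{(1-\ii\omega)\cosh(\pi\omega/2)}\ud\omega.
\]
In the strip $-1\le\operatorname{Im}\omega\le0$, the only zero of the denominator is a double zero at $-\ii$. It is cancelled by the numerator, since $u(-\ii)=v(\ii)=0$. The integrand decays exponentially, so we may move the contour to $\omega=z-\ii$ with $z\in\R$. There the denominator equals $-z\sinh(\pi z/2)$, and $u(z-\ii)=\overline{u(z+\ii)}$. The third term in \eqref{e.D} contributes the complex conjugate.
\end{proof}

For $s\in(0,1]$, define
\begin{equation}
\chi_s=1-\frac12\int(e_{sx}+e_{-sx})\ud\nu(x).
\end{equation}
On the real line we have $\chi_1=1-\Re\widehat\nu$ and $\lambda\chi_\tau=\varphi$, as well as
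\begin{equation}\label{e.chi}
\frac{s^2q}2\le\chi_s\le2-\frac{s^2q}2,
\end{equation}
because $|e_{sx}|\le1-s^2x^2/2$.

\begin{lemma}\label{l.barta}
For every $v\in\V$,
\begin{equation}
\int_\R|v|^2\log\Big(\frac{\chi_1}{\chi_\tau}\Big)w\ud\omega\le\log(1/\tau)\,(v,\NN v).
\end{equation}
\end{lemma}

\begin{proof}
The operator $\NN$ is symmetric and preserves real polynomials, so we may assume that $v$ is real. Fix $s\in[\tau,1)$. With $h=\operatorname{artanh}(sx)$,
\[
\chi_s(z)=\int\Big(1-\frac{\cos(zh)}{\cosh h}\Big)\ud\nu(x).
\]
This function is entire, bounded on horizontal strips, and zero at $\pm\ii$. For $|\operatorname{Im}z|\le1$ we have $|\cos(zh)|\le\cosh h$, and hence $\Re\chi_s(z)\ge0$. For any $\epsilon>0$, it follows that on this strip
\[
|\chi_s+\epsilon|\ge\max(\epsilon,|\chi_s|).
\]
We may therefore apply Lemma~\ref{l.form} to the pair $(v^2/(\chi_s+\epsilon),\chi_s)$. The weight $z\sinh(\pi z/2)$ is non-negative, so
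\[
\int_\R v^2\,\frac{\mathsf D\chi_s}{\chi_s+\epsilon}\,w\ud\omega\le\frac12\int_\R v^2w\ud\omega+\frac14\int_\R\frac{|v(z+\ii)|^2}{z\sinh(\pi z/2)}\ud z=(v,\NN v),
\]
where the equality is Lemma~\ref{l.form} for the pair $(v,v)$. By \eqref{e.Euler}, $\mathsf D\chi_s=s\partial_s\chi_s$. This is $O(1+|\omega|)$ on $\R$, locally uniformly in $s<1$. Using \eqref{e.chi} to let $\epsilon$ tend to zero gives
\[
\int_\R v^2\,(\partial_s\log\chi_s)\,w\ud\omega\le\frac1s\,(v,\NN v).
\]
Integrate over $s\in[\tau,s_1]$, and let $s_1$ tend to one by \eqref{e.chi} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.stable}]
By Lemma~\ref{l.caseA}, we may assume that $\lambda<2\alpha-1$. Since $\alpha<\lambda$, this forces $\alpha>1$. Set
\[
a=\frac{\alpha-1}2>0,\qquad\Lambda=1+\frac{7a}2,\qquad\ell(u)=\log\frac u{1-e^{-u}}.
\]
We have $r/2>a$ by Lemma~\ref{l.linear}, and $\lambda<1+4a$. By \eqref{e.chi}, the function $\varphi=\lambda\chi_\tau$ takes values in $[r/2,2\lambda-r/2]\subset[a,2\Lambda]$. Lemma~\ref{l.elementary} and compactness thus provide $\delta>0$ such that
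\begin{equation}\label{e.gap}
1+\log\Lambda-\ell(\varphi)\ge(1+\delta)\Lambda e^{-\varphi}\quad\text{on }\R.
\end{equation}
The assumption \eqref{e.hyp} reads $\chi_1\ge1-e^{-\varphi}$, so $\log(\chi_1/(\lambda\chi_\tau))\ge-\ell(\varphi)$. Let $v\in\V$. Applying the inequality $z\ge1+\log z$ to each eigenvalue of $\Lambda\lambda^{-1}\tau^{-\NN}$, and then Lemma~\ref{l.barta} and \eqref{e.gap}, we find that
\begin{align*}
\frac\Lambda\lambda\,(v,\tau^{-\NN}v)&\ge\Big(1+\log\frac\Lambda\lambda\Big)\|v\|^2+\log(1/\tau)\,(v,\NN v)\\
&\ge\int_\R|v|^2\Big(1+\log\Lambda+\log\frac{\chi_1}{\lambda\chi_\tau}\Big)w\ud\omega\ \ge\ (1+\delta)\Lambda\,(v,e^{-\varphi}v).
\end{align*}
Taking $v=Su$ with $u\in\V$ yields $\lambda(u,Se^{-\varphi}Su)\le\|u\|^2/(1+\delta)$. Since $\V$ is dense, $\kappa(\nu)\le1/(1+\delta)$.
\end{proof}

\section{Optimality of belief propagation}\label{s.posterior}

In this section we assume that $\rho\neq\delta_0$, and denote by $\nu^*$ the fixed point of $\B=\B_{t,\rho}$. We first study the iteration of $\B$, and then transfer the result to the graph.

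Consider the following random tree. The root has label $\sigma\sim P^*$. A node with label $\sigma'$ has, for each $\sigma''\in\{-1,+1\}$, an independent Poisson number of children with label $\sigma''$, with mean $t(c+\Delta\sigma'\sigma'')P^*(\sigma'')$. Each node carries an observation $y$ of its label, described by $\rho$. Let $X_k^-$ be the value obtained at the root by assigning $\m$ to each node at depth $k$ and applying $R$ recursively. Define $X_k^+$ in the same way, assigning to each node at depth $k$ its label. By induction and Bayes' formula, these variables have laws
\[
\nu_k^-=\B^k(\delta_{\m})\quad\text{and}\quad\nu_k^+=\B^k(P^*),
\]
and they are conditional expectations of $\sigma$. For $X_k^-$, the conditioning is on the unlabelled tree up to depth $k$ and the observations at depth less than $k$. For $X_k^+$, by the Markov property, it is on the whole tree, all observations, and the labels at depth at least $k$. Let $q_k^\pm=\E(X_k^\pm)^2$.

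\begin{lemma}\label{l.tree}
Both sequences $(\nu_k^\pm)$ converge to $\nu^*$. There exist $C<\infty$ and $\kappa_0<1$ such that $q_k^+-q_k^-\le C\kappa_0^k$ for all $k$.
\end{lemma}

\begin{proof}
The sequence $(X_k^-)$ is a bounded martingale and $(X_k^+)$ is a reverse martingale. Their laws therefore converge. By continuity of $\B$ the limits are fixed points, so both equal $\nu^*$. It follows that $e^{-\varphi_{\nu_k^\pm}}$ converges to $e^{-\varphi_{\nu^*}}$ pointwise and boundedly, and hence strongly as an operator. Since $S$ is compact, $\kappa(\nu_k^\pm)\to\kappa(\nu^*)<1$. By Lemma~\ref{l.contract}, $\mathsf d(\nu_k^+,\nu_k^-)$ decays geometrically, and we keep the term $n=2$ in \eqref{e.metric}.
\end{proof}

We treat the graph $\mathbf G_N$ and the enriched model together. In both, each pair $i\ne j$ is tested $n_{ij}$ times, and the successes form a multigraph. In the first model, $n_{ij}=1$ and $t=1$. In the second, the $n_{ij}$ are independent Poisson variables with mean $t(N-1)/N$, and the tests with $i=j$ carry no information.

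In the second model, let $y_i$ be the posterior mean of $\sigma_i^*$ given the tests on $\sigma_i^*x$. The successful ones form a Poisson process with intensity $(c+\Delta\sigma_i^*x)\ud\mu(x)$. By the law of large numbers, the failed ones contribute a likelihood proportional to $\exp(-\Delta\sigma_i\int x\ud\mu+o(1))$, with an error tending to zero in probability. The law of $y_i$ thus converges to $\rho=\Gamma(\mu)$.

In either model, we write $\D_N$ for the data and $\langle\cdot\rangle$ for the posterior average, and we define $x_i^{(k)}$ by \eqref{e.BP} with the relevant value of $t$.

\begin{proposition}\label{p.posterior}
For every $k\geq1$,
\begin{equation}\label{e.sandwich}
\limsup_{N\to\infty}\E\big(\langle\sigma_1\rangle-x_1^{(k)}\big)^2\le q_k^+-q_k^-.
\end{equation}
Moreover, the law of $(\langle\sigma_1\rangle,\langle\sigma_2\rangle)$ converges to $\nu^*\otimes\nu^*$, and $\langle\sigma_1\sigma_2\rangle-\langle\sigma_1\rangle\langle\sigma_2\rangle$ converges to zero in $L^2$.
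\end{proposition}

\begin{proof}
By the branching process approximation (see \cite[Chapter 3]{vdH}), the balls of radius $k$ around nodes $1$ and $2$, with their labels and observations, converge in law to two independent copies of the first $k$ generations of the tree. Hence the law of $(x_1^{(k)},x_2^{(k)})$ converges to $\nu_k^-\otimes\nu_k^-$, and
\begin{equation}\label{e.lower}
\E\big(\sigma_1^*-x_1^{(k)}\big)^2\to1-q_k^-.
\end{equation}
Let $A$ be the set of nodes at distance less than $k$ from node $1$, and define $Z=\E[\sigma_1^*\,|\,\D_N,(\sigma_j^*)_{j\notin A}]$. With $\beta_N=\operatorname{artanh}(\Delta/(N-c))$, the posterior weight of $\sigma$ is proportional to
\[
\prod_i(1+\sigma_iy_i)\prod_{\text{successes}}(1+\theta\sigma_i\sigma_j)\prod_{\text{failures}}e^{-\beta_N\sigma_i\sigma_j}.
\]
As $A$ is determined by the data, $Z$ is the mean of $\sigma_1$ under this weight with $\sigma_j=\sigma_j^*$ frozen for $j\notin A$. Chernoff's bound and a union bound show that, in probability,
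\[
\max_i\Big|\frac1N\sum_{j\ne i}n_{ij}\sigma_j^*-t\m\Big|\to0\quad\text{and}\quad\frac1N\max_{i\neq j}n_{ij}\to0.
\]
The size of $A$ and the number of successes touching $A$ are tight, and $N\beta_N\to\Delta$. The failures therefore contribute a factor proportional to $\exp(-t\Delta\m\sum_{i\in A}\sigma_i+o(1))$, uniformly in $(\sigma_i)_{i\in A}$. When the ball is a tree and the error $o(1)$ is dropped, summing out the spins from the leaves upwards is exactly the recursion \eqref{e.R} started from the labels at depth $k$. So $Z$ converges in law to $X_k^+$, and $\E(\sigma_1^*-Z)^2=1-\E Z^2\to1-q_k^+$. By orthogonality and \eqref{e.lower},
\[
\E\big(Z-\langle\sigma_1\rangle\big)^2+\E\big(\langle\sigma_1\rangle-x_1^{(k)}\big)^2=\E\big(\sigma_1^*-x_1^{(k)}\big)^2-\E(\sigma_1^*-Z)^2\to q_k^+-q_k^-.
\]
This proves \eqref{e.sandwich}. On the event $\{2\notin A\}$, whose probability tends to one,
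\[
\langle\sigma_1\sigma_2\rangle-\langle\sigma_1\rangle\langle\sigma_2\rangle=\E\big[\sigma_2^*\big(Z-\langle\sigma_1\rangle\big)\,\big|\,\D_N\big].
\]
The remaining claims follow from Lemma~\ref{l.tree} by letting $N$ and then $k$ tend to infinity.
\end{proof}

Theorem~\ref{t.BP} follows from Lemma~\ref{l.tree} and Proposition~\ref{p.posterior} applied to $\mathbf G_N$.

\section{The Hamilton-Jacobi equation}\label{s.HJ}

We begin by recalling what we need from \cite{DM1}. By Lemmas 2.1 and 2.4 there,
\begin{align}
\partial_t\overline F_N(t,\mu)&=\tfrac12\E g\big(\langle\sigma_1\sigma_2\rangle\big)+O(N^{-1}),\label{e.dt}\\
D_\mu\overline F_N(t,\mu,x)&=\E g\big(\langle\sigma_1\rangle x\big)+O(N^{-1}),\label{e.dmu}
\end{align}
uniformly in $(t,\mu,x)$. By Lemma 3.5 and Proposition 3.6 there, $\psi$ is continuous and $\overline F_N(0,\mu)\to\psi(\mu)$.

The solution $f$ is constructed in \cite{DM2} and \cite[Section 3]{DM1} as follows. Let $\mathbb D_K=2^{-K}\mathbb Z\cap[-1,1)$ and $n_K=|\mathbb D_K|$. For $x\in\R_{\ge0}^{\mathbb D_K}$ and $\mu\in\M_+$, set
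\[
\mu_x=\frac1{n_K}\sum_{j\in\mathbb D_K}x_j\delta_j\quad\text{and}\quad x^{(K)}(\mu)=\big(n_K\,\mu[j,j+2^{-K})\big)_{j\in\mathbb D_K},
\]
where the last interval is taken closed. Fix $b$ with $\widetilde g=g+b>0$, and write $\widetilde G=n_K^{-2}(\widetilde g(jj'))_{j,j'}$ and $|y|_*=n_K\max_j|y_j|$. There is a non-linearity $\mathsf H_K$, Lipschitz for $|\cdot|_*$ uniformly in $K$, such that $\mathsf H_K(\widetilde Gx)=\frac12\widetilde Gx\cdot x$ whenever $\mu_x$ is a probability measure \cite[Proposition 3.8]{DM1}. The equation
\begin{equation}\label{e.HJK}
\partial_tu=\mathsf H_K(\nabla u)\quad\text{on }\R_{>0}\times\R_{>0}^{\mathbb D_K}
\end{equation}
has a unique Lipschitz viscosity solution $f_K$ with initial condition $\psi(\mu_x)+b\mu_x[-1,1]$, and Lipschitz subsolutions and supersolutions obey the comparison principle \cite[Proposition 3.12 and Lemma 3.13]{DM1}. By definition,
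\begin{equation}\label{e.deff}
f(t,\mu)=\lim_{K\to\infty}f_K\big(t,x^{(K)}(\mu)\big)-b\mu[-1,1]-\frac{bt}2.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.HJ}]
If $\mu$ is not degenerate and $t>0$, then Proposition~\ref{p.posterior}, \eqref{e.dt} and \eqref{e.dmu} give the bounded convergence
\begin{equation}\label{e.derlim}
\partial_t\overline F_N(t,\mu)\to\frac12\int G_{\nu_{t,\mu}}\ud\nu_{t,\mu}\quad\text{and}\quad D_\mu\overline F_N(t,\mu,x)\to G_{\nu_{t,\mu}}(x).
\end{equation}

\step{1: the limit free energy.}
Suppose first that $\nu=\nu_{t,\mu}\ne\delta_0$, and let $\mu_s=\mu+(t-s)\nu$. For $s<t$, the measure $\mu_s$ is not degenerate and $\Gamma(\mu_s+s\nu)=\nu$, so $\nu_{s,\mu_s}=\nu$. By \eqref{e.derlim},
\[
\frac{\mathrm d}{\mathrm ds}\overline F_N(s,\mu_s)\to-\frac12\int G_\nu\ud\nu.
\]
Integrating over $[0,t]$ shows that $\overline F_N(t,\mu)$ converges to $F(t,\mu):=\Par_{t,\mu}(\nu_{t,\mu})$.

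If $\nu_{t,\mu}=\delta_0$, then $\delta_0$ is the only solution to \eqref{e.FP}. By compactness and the continuity of $\Gamma$, we have $\nu_{t,\mu+\epsilon\delta_1}\to\delta_0$ as $\epsilon\to0$. The same conclusion then follows from the first case, the continuity of $\psi$ and the Lipschitz bound implied by \eqref{e.dmu}.

\step{2: $F$ is a classical solution.}
Let $\mu$ be non-degenerate. If $(t_n,\mu_n)\to(t,\mu)$, then every limit point of $(\nu_{t_n,\mu_n})$ solves \eqref{e.FP}, and so equals $\nu_{t,\mu}$. The limits in \eqref{e.derlim} are therefore continuous in $(t,\mu)$. Integrating \eqref{e.derlim} along segments shows that they are the derivatives of $F$, and so $\partial_tF=\mathsf C_\infty(D_\mu F)$.

\step{3: $F=f$.}
The function $u(t,x)=F(t,\mu_x)+b\mu_x[-1,1]+bt/2$ is Lipschitz by \eqref{e.dt} and \eqref{e.dmu}, and it has the same initial condition as $f_K$. By Step 2, it is continuously differentiable on $\R_{>0}\times\R_{>0}^{\mathbb D_K}$. Writing $\nu=\nu_{t,\mu_x}$, we have
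\[
\partial_tu=\frac12\iint\widetilde g(yy')\ud\nu(y)\ud\nu(y')\quad\text{and}\quad n_K\,\partial_{x_j}u=\int\widetilde g(jy)\ud\nu(y).
\]
Let $z=x^{(K)}(\nu)$. Since $g$ is Lipschitz,
\[
\big|\partial_tu-\tfrac12\widetilde Gz\cdot z\big|+\big|\nabla u-\widetilde Gz\big|_*\le2\|g'\|_\infty2^{-K}.
\]
Thus $|\partial_tu-\mathsf H_K(\nabla u)|\le C2^{-K}$ with $C$ independent of $K$. The functions $u-C2^{-K}t$ and $u+C2^{-K}t$ are respectively a subsolution and a supersolution to \eqref{e.HJK}, so $|u-f_K|\le C2^{-K}t$. Finally, \eqref{e.dmu} implies that
\[
\big|F(t,\mu)-F\big(t,\mu_{x^{(K)}(\mu)}\big)\big|\le\|g'\|_\infty\,\mu[-1,1]\,2^{-K}.
\]
Letting $K$ tend to infinity in \eqref{e.deff} gives $F=f$. The formula for the mutual information follows from \eqref{e.MI}.
\end{proof}

\section{The assortative variational formula}\label{s.var}

The Fourier representation also makes it easy to expand $\Par=\Par_{1,0}$ around $\delta_0$.

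\begin{proof}[Proof of Proposition~\ref{p.var}]
The function $\gamma(z)/z^2=\int_0^1\frac{1-s}{1+sz}\ud s$ is strictly decreasing, so the range of $c$ is non-empty. Throughout the proof, $t=1$ and $\rho=\delta_0$.

\step{1: the limit is $\Par(\delta_0)$.}
Suppose that $\nu\ne\delta_0$ is a fixed point, with second moment $q$. Its reflection is also a fixed point, so $\nu$ is symmetric by Theorem~\ref{t.unique}. Then $1-\widehat\nu=1-e^{-\varphi_\nu}<\varphi_\nu$. Integrating by means of \eqref{e.sech} gives $q<c\theta^2q$, which contradicts $c\le\theta^{-2}$. By Theorem~\ref{t.HJ}, $\overline F_N(1,0)\to\Par(\delta_0)$.

\step{2: a formula for $\Par$.}
Let $\nu\in\M_{1/2}$ and $\eta(x)=\frac12(\gamma(x)+\gamma(-x))$. In the notation of the proof of Lemma~\ref{l.fourier}, set $Z=(L_{+1}+L_{-1})/2$. Then \eqref{e.psi} reads $\psi(\nu)=c\log c-c+\E_0Z\log Z$. Since $L_\sigma=Z(1+\sigma R)$,
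\[
\E_0Z\log Z=\frac12\sum_\sigma\E_0L_\sigma\log L_\sigma-\E_0Z\eta(R)=c\int\eta(\theta x)\ud\nu(x)-\int\eta\ud\B(\nu).
\]
We have $\eta(x)=\int\Re k_x\,w\ud\omega$. Indeed, both sides are even and vanish at zero, and both have second derivative $1/(1-x^2)$ by \eqref{e.sech} and \eqref{e.second}. We also have $g(z)=c\log c-c+\Delta z\log c+c\gamma(\theta z)$. Lemma~\ref{l.fourier} now gives
\begin{equation}\label{e.P}
\Par(\nu)-\Par(\delta_0)=\int_\R\Re\big(e^{-\Phi_\nu}-1+\Phi_\nu\big)w\ud\omega-\frac c2\iint\gamma(\theta xy)\ud\nu(x)\ud\nu(y).
\end{equation}

\step{3: a measure with a larger value.}
Let $\nu_\epsilon=\epsilon\delta_1+(1-\epsilon)\delta_{-\epsilon/(1-\epsilon)}\in\M_{1/2}$. As $\epsilon\to0$, the functions $\Phi_{\nu_\epsilon}/\epsilon$ converge pointwise to $ck_\theta$ and are bounded by a multiple of $1+\omega^2$. Moreover, $|e^{-z}-1+z|\le|z|^2/2$ when $\Re z\ge0$. By Lemma~\ref{l.basis},
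\[
\int_\R k_\theta^2\,w\ud\omega=(k_{-\theta},k_\theta)=\sum_{n\ge2}\frac{(-\theta^2)^n}{n(n-1)}=\gamma(\theta^2).
\]
Dominated convergence in \eqref{e.P} therefore yields
\[
\lim_{\epsilon\to0}\frac{\Par(\nu_\epsilon)-\Par(\delta_0)}{\epsilon^2}=\frac c2\big(c\gamma(\theta^2)-\gamma(\theta)\big)>0.\qedhere
\]
\end{proof}

\appendix
\section{An elementary inequality}\label{s.app}

In this appendix we prove the inequality behind \eqref{e.gap}. Recall that $\ell(u)=\log\frac u{1-e^{-u}}=-\log\int_0^1e^{-su}\ud s$.

\begin{lemma}\label{l.elementary}
Let $a>0$ and $\Lambda=1+7a/2$. For every $u\in[a,2\Lambda]$,
\[
\ell(u)+\Lambda e^{-u}<1+\log\Lambda.
\]
\end{lemma}

\begin{proof}
The function
\[
e^u\ell'(u)=\frac{\int_0^1se^{(1-s)u}\ud s}{\int_0^1e^{-su}\ud s}
\]
is increasing. The derivative of $\ell(u)+\Lambda e^{-u}$ can thus only change sign from negative to positive, and it suffices to check the two endpoints.

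At $u=2\Lambda$, the bound $\Lambda\ge1$ gives $\ell(2\Lambda)\le\log\Lambda+\ell(2)$ and $\Lambda e^{-2\Lambda}\le e^{-2}$. We conclude since $\ell(2)<0.84$ and $e^{-2}<0.14$.

At $u=a$, set $z=\Lambda e^{-a}$. If $z\le1$, it suffices to note that $\ell(a)\le\log(1+a)<\log\Lambda$. Suppose that $z>1$. Jensen's inequality gives $\ell(a)\le a/2$, and we have $\log z\ge2(z-1)/(z+1)$. Since $(1+a)e^{-a}\le1$, we also have $z-1\le b:=\frac52ae^{-a}$. Hence
\[
\ell(a)+z-1-\log\Lambda\le-\frac a2+z-1-\log z\le-\frac a2+\frac{(z-1)^2}{z+1}\le-\frac a2+\frac{b^2}{2+b}.
\]
The right side is negative exactly when $b(b-a/2)<a$. As $b-a/2\le2ae^{-a}$, we have $b(b-a/2)\le5a^2e^{-2a}\le\frac5{2e}a<a$.
\end{proof}

\end{document}
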